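\documentclass[12pt,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}(\mathbb{R}^d)}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\bY}{\boldsymbol{Y}}
\newcommand{\mr}{\mathrm{r}}
\newcommand{\ma}{\mathrm{a}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Morse ground states and their particle approximation]{Uniqueness of Morse ground states and the sharp rate of convergence of discrete minimisers}
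\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interaction energy of an unstable Morse potential in dimensions two and three. Although this energy is not convex, we prove that it has exactly one minimiser up to translations, that this minimiser is radial and supported on a whole ball, and that the excess energy of any measure controls its squared distance to the minimiser. It follows that $N$-particle minimisers converge at the rate $N^{-1/d}$ in the Wasserstein distance, which is optimal. The results hold throughout the unstable attractive-repulsive range of parameters, and for a wider class of potentials. The main tool is a symmetrisation principle for obstacle problems of order between two and four.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Place $N\geq2$ particles of mass $1/N$ at the points of a configuration $\bX=(x_1,\dots,x_N)\in\R^{Nd}$, and let them interact through a pair potential $W$. Their \emph{discrete interaction energy}, and its \emph{continuum} counterpart on the set $\PP$ of probability measures, are
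\[
E_N(\bX):=\frac1{2N^2}\sum_{i\neq j}W(x_i-x_j),\qquad
E(\rho):=\frac12\iint W(x-y)\dd\rho(x)\dd\rho(y).
\]
Global minimisers of $E_N$ and of $E$ are called \emph{discrete} and \emph{continuum minimisers}. A potential which vanishes at infinity is \emph{unstable} if $E$ takes a negative value. For a large class of unstable potentials, Ca\~nizo and Patacchini \cite{CP} proved that the empirical measures $\mu_{\bX}:=\frac1N\sum_i\delta_{x_i}$ of discrete minimisers converge, along a subsequence and after translations, to a continuum minimiser. They asked for the rate of this convergence, and pointed out the obstacle: it is not even known whether the continuum minimiser is unique.

We answer both questions for the model that motivated their work, the \emph{Morse potential}
\begin{equation}\label{eq:morse}
W(x)=C_\mr\,e^{-|x|/\ell_\mr}-C_\ma\,e^{-|x|/\ell_\ma},\qquad C_\mr,C_\ma>0,\quad 0<\ell_\mr<\ell_\ma .
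\end{equation}
If $C_\mr/C_\ma\leq\ell_\mr/\ell_\ma$, then $W$ is radially increasing and all particles collapse to a point. If $C_\mr/C_\ma\geq(\ell_\ma/\ell_\mr)^d$, then $\widehat W>0$ almost everywhere and there is no continuum minimiser. Swarms of finite, positive size occur in the remaining range
\begin{equation}\label{eq:range}
\frac{\ell_\mr}{\ell_\ma}<\frac{C_\mr}{C_\ma}<\Big(\frac{\ell_\ma}{\ell_\mr}\Big)^d,
\end{equation}
and we treat all of it. We write $d_1$ for the Wasserstein distance of order one.

\begin{thm}[Main result]\label{thm:main}
Let $d\in\{2,3\}$, let $W$ be given by \eqref{eq:morse}--\eqref{eq:range}, and set $b=1$. More generally, let $W$ and $b$ be as in Hypothesis \ref{hyp} of Section \ref{sec:prelim}. There are $c,C>0$, depending only on $W$ and $d$, such that the following holds.
\begin{enumerate}
\item\label{it:unique} Up to translations, $E$ has exactly one minimiser $\rho_*$. It can be taken to be radial, and its support is then a closed ball $\overline B_R$ with $R>0$.
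\item\label{it:stable} For every $\mu\in\PP$,
\[
E(\mu)-E(\rho_*)\geq c\inf_{z\in\R^d}\big\|\mu-\rho_*(\cdot-z)\big\|_{H^{-(d+b)/2}(\R^d)}^2 .
\]
\item\label{it:rate} For all large $N$, every discrete minimiser $\bX_N$ with centre of mass at the origin satisfies
\begin{gather}
c\,N^{-1/d}\leq d_1(\mu_{\bX_N},\rho_*)\leq C\,N^{-1/d},\label{eq:rate}\\
c\,N^{-1-b/d}\leq E_N(\bX_N)+\frac{W(0)}{2N}-E(\rho_*)\leq C\,N^{-1-b/d}.\label{eq:gap}
\end{gather}
As $N\to\infty$, the set of its particles converges to $\overline B_R$ in the Hausdorff distance.
\end{enumerate}
\end{thm}

For Morse potentials, discrete minimisers exist for every $N$ by \cite[Theorem 1.1]{CP}. The lower bound in \eqref{eq:rate} holds for any $N$ points whatsoever. Hence, up to a constant, no configuration approximates $\rho_*$ better than a discrete minimiser does. Part \eqref{it:stable} also applies to configurations which only have low energy, such as those produced by a numerical descent. In dimension three the Morse minimiser has a closed form; see Remark \ref{rem:explicit}.

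Our method uses the structure of $W$. It does not give a rate for every potential allowed in \cite{CP}, and it does not cover Morse potentials in dimension $d\geq4$.

\medskip
\noindent\textbf{Previous results and motivation.}
The Morse potential has been a standard model of swarming since \cite{LRC,DCBC}, and minimisers of its energy are the spatial profiles of flocks. Their existence is known from \cite{CCP,SST}. Bernoff and Topaz \cite{BT11} computed the one-dimensional equilibria explicitly; higher dimensions are discussed in \cite{BT13}. The difficulty of the Morse kernel for $d=2,3$ led to the introduction of the quasi-Morse potentials \cite{CMP,CHM}, which have a Newtonian singularity and admit explicit radial stationary states. To our knowledge, neither uniqueness nor radial symmetry of the minimiser had been proved for \eqref{eq:morse}--\eqref{eq:range} in these dimensions.

Most uniqueness results for interaction energies rest on the convexity of $E$ along line segments; see \cite{Lopes,CS,FM} for power laws. Shu \cite{ShuLIC} observed that convexity on a ball containing all minimisers is enough, and used this to treat exponents slightly outside the convex range. The quantitative results on discrete minimisers that we know of also concern convex energies, such as confined Riesz gases \cite{PS} and Riesz-type potentials on the torus \cite{ShuW}. We refer to \cite{CR} for a review. In the range \eqref{eq:range}, however, $\widehat W$ is negative on a ball, so that $E$ is strictly concave along an infinite-dimensional space of directions. Symmetry cannot be expected on general grounds either, since radial potentials may have only nonradial minimisers \cite{ShuBreak}.

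\medskip
\noindent\textbf{Strategy of proof.}
Rearranging $\rho$ increases both the repulsion and the attraction. We rearrange instead the screened potential $\phi=A^{-1}\rho$, where $A=\ell_\mr^{-2}-\Delta$. In terms of $\phi$, the energy is a Dirichlet form minus an interaction with a radially decreasing kernel, so it decreases when $\phi$ is replaced by its symmetric decreasing rearrangement $\phi^*$. The price is that $A\phi^*$ need not be a positive measure. What survives is an inequality of Talenti's type \cite{Talenti,ALT}: no ball centred at the origin has mass greater than one.

This inequality allows us to compare $A\phi^*$ with a true probability measure, provided that the latter solves an obstacle problem and has a radially monotone potential. That problem has order $d+b$, which is three or four for \eqref{eq:morse}, so it has no maximum principle. We therefore impose monotonicity of the potential as a constraint, and prove positivity of the measure afterwards. Monotonicity lets us cut the potential at any critical radius into two pieces of fixed sign, and each piece can be handled by two maximum principles of order at most two. This is the main new step. A maximum principle for the Laplacian of the potential, with the same threshold $b=4-d$, was used for convex energies by Carrillo and Shu \cite{CS}.

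Once a minimiser is known to fill a ball, $E$ is convex on that ball. Since $\widehat W$ changes sign only once, a Paley--Wiener argument makes this convexity strict when the centre of mass is fixed. Uniqueness then follows in the spirit of \cite{ShuLIC}, and so does stability. The passage from stability to a rate uses standard tools.

\medskip
Section \ref{sec:prelim} states the hypothesis and its first consequences. Section \ref{sec:shape} determines the shape of continuum minimisers, and Section \ref{sec:unique} proves parts \eqref{it:unique} and \eqref{it:stable} of the main result. Part \eqref{it:rate} is proved in Section \ref{sec:limit}.

\section{Preliminaries and hypotheses}\label{sec:prelim}

We write $B_r$ for the open ball of radius $r$ centred at the origin and $\omega_d$ for the area of the unit sphere. Radial functions and sets are identified with their profiles in $r=|x|$. The Fourier transform is $\widehat f(\xi)=\int e^{-i\xi\cdot x}f(x)\dd x$, and $p_t$ is the heat kernel, with $\widehat p_t=e^{-t|\xi|^2}$ and $p_0=\delta_0$. A \emph{Gaussian mixture} is a measure $\int_{[0,\infty)}p_t\dd\vartheta(t)$, where $\vartheta$ is a finite positive measure.

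\begin{hyp}\label{hyp}
The dimension is $d\in\{2,3\}$ and, up to a positive factor,
\begin{equation}\label{eq:hyp}
\widehat W(\xi)=\frac1{(\alpha^2+|\xi|^2)^{\sigma}}\Big(1-\frac{\widehat H(\xi)}{\alpha^2+|\xi|^2}\Big),\qquad \sigma:=\frac{d+b}2 .
\end{equation}
Here $\alpha>0$, $0<b<2$ and $b\leq4-d$. The measure $H$ is a Gaussian mixture which is not a multiple of $\delta_0$, and $\widehat H(0)>\alpha^2$.
\end{hyp}

Thus $1<\sigma\leq2$ and $\sigma>d/2$. The exponent $b$ describes the repulsion at the origin, and the last condition expresses instability.

\begin{lem}\label{lem:morse}
For $d\in\{2,3\}$ the potentials \eqref{eq:morse}--\eqref{eq:range} satisfy Hypothesis \ref{hyp} with $b=1$.
\end{lem}

\begin{proof}
Let $\alpha=1/\ell_\mr$, $\beta=1/\ell_\ma$ and $\lambda=C_\ma\beta/(C_\mr\alpha)$. The first inequality in \eqref{eq:range} says that $\lambda<1$. The Fourier transform of $e^{-\alpha|x|}$ is $c_d\,\alpha(\alpha^2+|\xi|^2)^{-\sigma}$ with $\sigma=(d+1)/2$. Hence $\widehat W$ is a positive multiple of $(\alpha^2+|\xi|^2)^{-\sigma}(1-\lambda e^{\sigma j})$, where
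\[
j(\xi):=\log\frac{\alpha^2+|\xi|^2}{\beta^2+|\xi|^2}=\int_{\beta^2}^{\alpha^2}\frac{\dd\tau}{\tau+|\xi|^2}.
\]
Dividing by $1-\lambda$ we obtain \eqref{eq:hyp} with
\[
\widehat H=\frac\lambda{1-\lambda}\bigg(\int_{\beta^2}^{\alpha^2}\Big(1+\frac{\alpha^2-\tau}{\tau+|\xi|^2}\Big)\dd\tau\bigg)\sum_{n\geq1}\frac{\sigma^nj^{n-1}}{n!}.
\]
Fourier transforms of Gaussian mixtures include the positive constants and the functions $(\tau+|\xi|^2)^{-1}$. They are closed under products, and under positive sums and integrals which are finite at $\xi=0$. So $H$ is a Gaussian mixture, and $\widehat H$ is not constant. The second inequality in \eqref{eq:range} says that $\widehat W(0)<0$, that is, $\widehat H(0)>\alpha^2$.
\end{proof}

From now on Hypothesis \ref{hyp} is in force, with the positive factor equal to one. Let $A:=\alpha^2-\Delta$. For $s>0$ the kernel of $A^{-s}$ is the positive, integrable function
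\[
G_s=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-\alpha^2t}p_t\dd t,
\]
and $W=G_\sigma-G_{\sigma+1}*H$. We denote duality pairings by $\langle\cdot,\cdot\rangle$. On $H^{-\sigma}=H^{-\sigma}(\R^d)$ we use the inner product $(\nu,\nu'):=\langle\nu,A^{-\sigma}\nu'\rangle$ and its norm $\|\cdot\|$. Let $K\nu:=A^{-1}(H*\nu)$. The multiplier of $K$ is positive, strictly decreasing in $|\xi|$, and tends to zero at infinity. We set
\[
Q(\nu):=\|\nu\|^2-(\nu,K\nu)=(2\pi)^{-d}\int\widehat W\,|\widehat\nu|^2\dd\xi .
\]
Since $\sigma>d/2$, finite measures belong to $H^{-\sigma}$, with norm bounded by a constant times their total variation, and narrow convergence implies convergence in this norm. Moreover $E=Q/2$ on $\PP$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:sup}
\|W*\nu\|_{L^\infty}\leq C\|\nu\|.
\end{equation}

\begin{lem}\label{lem:basic}
The following statements hold.
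\begin{enumerate}
\item $W$ is continuous, vanishes at infinity, and is real analytic away from $0$.
\item $|W(0)-W(x)|\leq C|x|^b$ for all $x$, and $W(x)<W(0)$ for small $x\neq0$.
\item There is $k_0>0$ such that $\widehat W(\xi)$ has the sign of $|\xi|-k_0$.
\item $e_*:=\inf_{\PP}E$ is negative.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\widehat W$ is integrable, and both $G_\sigma$ and $G_{\sigma+1}*H$ are Laplace transforms of positive measures in the variable $|x|^2$. This gives (1). Next,
\[
W(0)-W(x)=(2\pi)^{-d}\int(1-\cos(\xi\cdot x))\widehat W(\xi)\dd\xi,
\]
where $|\xi|^{d+b}\widehat W(\xi)$ is bounded and tends to $1$ at infinity. Substituting $\xi=\eta/|x|$ shows that $(W(0)-W(x))/|x|^b$ is bounded and has a positive limit at $0$, which gives (2). Statement (3) holds because the multiplier of $K$ decreases strictly from a value greater than $1$ to $0$. Finally, $\widehat W(0)<0$ implies $E(p_t)<0$ for large $t$.
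\end{proof}

We also need compactness of minimising sequences. The argument is the concentration-compactness one of \cite{SST}.

\begin{lem}\label{lem:compact}
If $\mu_n\in\PP$ and $E(\mu_n)\to e_*$, then a subsequence converges narrowly, after translations, to a minimiser of $E$.
\end{lem}

\begin{proof}
Choose $r$ such that $|W|\leq|e_*|$ outside $B_r$. Then
\[
2E(\mu_n)\geq e_*-\|W\|_{L^\infty}\sup_x\mu_n(x+B_r).
\]
As $e_*<0$, after translations a subsequence converges vaguely to a measure $\mu$ of mass $\gamma\in(0,1]$. If $r_n\to\infty$ slowly enough, the restriction $\mu_n'$ of $\mu_n$ to $B_{r_n}$ converges narrowly to $\mu$. By \eqref{eq:sup}, $W*\mu_n'$ converges uniformly to $W*\mu$, which vanishes at infinity. So the interaction between $\mu_n'$ and $\mu_n-\mu_n'$ tends to zero, and $e_*\geq(\gamma^2+(1-\gamma)^2)e_*$. This forces $\gamma=1$. The convergence is therefore narrow, and $E(\mu)=e_*$.
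\end{proof}

Finally we recall Riesz's rearrangement inequality and Lieb's description of its equality case \cite[Theorems 3.7 and 3.9]{LL}. Let $f,g\in L^2(\R^d)$ be nonnegative, with symmetric decreasing rearrangements $f^*,g^*$, and let $k\geq0$ be integrable, radial and nonincreasing. Then
\begin{equation}\label{eq:riesz}
\langle f,k*g\rangle\leq\langle f^*,k*g^*\rangle .
\end{equation}
If $k$ is strictly decreasing, $f=g$ and equality holds, then $f$ is a translate of $f^*$.

\section{Shape of continuum minimisers}\label{sec:shape}

The aim of this section is the following result.

\begin{thm}\label{thm:shape}
Every minimiser of $E$ is a translate of a radial measure $\rho$ which has the following properties for some $R>0$.
\begin{enumerate}
\item $\supp\rho=\overline B_R$, and on each ball $B_r$ with $r<R$ the measure $\rho$ is bounded below by a positive multiple of Lebesgue measure.
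\item $W*\rho$ is radially nondecreasing. It equals $2e_*$ on $\overline B_R$ and is strictly larger outside.
\end{enumerate}
\end{thm}

\subsection{A radial obstacle problem}

We first construct the measure with which an arbitrary $\rho$ will be compared.

\begin{prop}\label{prop:obstacle}
Let $h\in L^1\cap L^2(\R^d)$ be radial and strictly decreasing, with $\int h>1$. There exist $R\geq0$ and a radial $\mu\in\PP$, supported in $\overline B_R$, such that
\[
y:=G_\sigma*(h-\mu)
\]
is radially nonincreasing and constant on $\overline B_R$. On each $B_r$ with $r<R$, the measure $\mu$ is bounded below by a positive multiple of Lebesgue measure.
\end{prop}

To avoid questions of regularity we replace $A^{\sigma-1}$ by an operator $L$ whose leading part is local. If $\sigma=2$ we simply take $L=A$. If $\theta:=\sigma-1\in(0,1)$ we take, for $0<\e\leq1$,
\begin{equation}\label{eq:L}
L=\e A+c_\theta\int_0^{1/\e}A(A+\tau)^{-1}\tau^{\theta-1}\dd\tau,\qquad c_\theta:=\frac{\sin\pi\theta}\pi .
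\end{equation}
The multiplier of $L$ has a positive lower bound independent of $\e$, and converges pointwise to that of $A^{\sigma-1}$ as $\e\to0$. Let $M:=AL$. From the identity $A(A+\tau)^{-1}=1-\tau(A+\tau)^{-1}$ we get, in both cases,
\begin{equation}\label{eq:LM}
Lf=aAf+\kappa f-J*f,\qquad Mf=aA^2f+\kappa Af-\kappa'f+J'*f,
\end{equation}
where $a>0$, $\kappa,\kappa'\geq0$, and
\begin{equation}\label{eq:signs}
J,J'\in L^1\cap L^2(\R^d),\qquad J\geq0,\qquad J'\geq0,\qquad \int J\leq\kappa .
\end{equation}
Indeed, for $\sigma=2$ only the terms containing $a=1$ are present. For \eqref{eq:L} we have $a=\e$ and $\kappa=c_\theta\int_0^{1/\e}\tau^{\theta-1}\dd\tau$. The functions $J$ and $J'$ are obtained by integrating the kernel of $(A+\tau)^{-1}$ against $c_\theta\tau^{\theta}\dd\tau$ and $c_\theta\tau^{\theta+1}\dd\tau$ over $(0,1/\e)$. This kernel is positive, has integral $(\alpha^2+\tau)^{-1}$, and is bounded in $L^2$ because $d\leq3$. We write $M_0>0$ for the multiplier of $M$ at $\xi=0$, so that $M1=M_0$.

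\begin{lem}\label{lem:obstacle}
Let $h\in L^1\cap L^2(\R^d)$ be continuous, positive, radial and nonincreasing, with $\int h>1$. There exist $R>0$ and a radial nonincreasing $y\in H^2(\R^d)$, constant on $B_R$, such that $\mu:=h-My$ is a probability measure supported in $\overline B_R$ and
\[
\mu\geq(h-h(R))_+\dd x .
\]
\end{lem}

\begin{proof}
As $d\leq3$, evaluation at the origin is continuous on $H^2(\R^d)$. The functional
\[
\tfrac12\langle My,y\rangle-\langle h,y\rangle+y(0)
\]
is continuous, convex and coercive on $H^2(\R^d)$. Let $y$ minimise it on the closed convex cone of radial nonincreasing functions. Then $y\geq0$, and $p:=-y'$ is continuous and nonnegative on $(0,\infty)$. Define
\[
O:=\{r>0: p(r)>0\},\qquad w:=Ay=\alpha^2y+p'+\frac{d-1}r\,p\in L^2(\R^d).
\]
By \eqref{eq:LM},
\begin{equation}\label{eq:mu}
\mu:=h-My=a\Delta w+g,\qquad g:=h-(a\alpha^2+\kappa)w+J*w\in L^2(\R^d).
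\end{equation}

\textit{Step 1: optimality conditions.} For $\zeta\in C_c^\infty(0,\infty)$ let $f(x)=\int_{|x|}^\infty\zeta(r)\dd r$. The function $y+tf$ is admissible for all $t>0$ if $\zeta\geq0$, and for small $t$ of either sign if $\supp\zeta\subset O$. So $\langle\mu,f\rangle\leq f(0)=\int\zeta$ in the first case, with equality in the second. Integration by parts gives $\langle\mu,f\rangle=\langle m,\zeta\rangle$, where $m$ is the distribution on $(0,\infty)$ given by
\[
m(r):=a\,\omega_d\,r^{d-1}w'(r)+\int_{B_r}g .
\]
Therefore
\begin{equation}\label{eq:flux}
m\leq1\ \text{ on }(0,\infty),\qquad m=1\ \text{ on }O.
\end{equation}

\textit{Step 2: regularity.} By \eqref{eq:flux}, $w'$ is bounded above by a continuous function on $(0,\infty)$, and equals that function on $O$. In particular $w'$ is a Radon measure, so $w$ and $p'$ are locally bounded, and hence so is $p''-w'$. On any interval $I\Subset(0,\infty)$ we thus have $p''\leq C$, and also $p''\geq-C$ on $I\cap O$.

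Let $\delta>0$. On $I\cap O$ the function $(p-\delta)_+$ is the maximum of two functions with second derivative at least $-C$, and it vanishes near $I\setminus O$. So its second derivative is at least $-C$ on all of $I$. Letting $\delta\to0$ we find that $p''$ is locally bounded on $(0,\infty)$.

Consequently $w$ is locally Lipschitz on $(0,\infty)$. Since $p\geq0$, we have $p'=0$ wherever $p=0$, and so
\begin{equation}\label{eq:contact}
w=\alpha^2y\quad\text{on }(0,\infty)\setminus O.
\end{equation}
The function $g$ is continuous away from the origin. Differentiating $m=1$ then shows that $w\in C^2(O)$ and $My=h$ on $O$.

\textit{Step 3: behaviour at zero and at infinity.} Since $\int_{B_r}g\to0$ as $r\to0$, there are $r_0,c>0$ such that $w'\geq c\,r^{1-d}$ on $O\cap(0,r_0)$. We claim that
\begin{equation}\label{eq:origin}
w\geq\alpha^2y\quad\text{on }(0,r_0).
\end{equation}
The function $w-\alpha^2y=-\Delta y$ vanishes off $O$ and has positive derivative on $O\cap(0,r_0)$. If it were negative at some $r<r_0$, it would be negative on all of $(0,r)$. This would give $\omega_dr^{d-1}y'(r)=\int_{B_r}\Delta y>0$, which is impossible, and the claim follows. It also follows that $p$ has a zero in $(0,r_0)$: otherwise $w(r)\to-\infty$ as $r\to0$, because $d\geq2$.

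For $r\geq1$ we have $|\int_{B_r}g|\leq Cr^{d/2}\leq Cr^{d-1}$, so $w'$ is bounded above on $[1,\infty)$. As $w\in L^2(\R^d)$, this implies
\begin{equation}\label{eq:infinity}
\limsup_{r\to\infty}w(r)\leq0 .
\end{equation}

\textit{Step 4: cutting at a critical radius.} Let $r_*>0$ be any zero of $p$, and let $\ell:=y(r_*)\geq0$. We show that
\begin{equation}\label{eq:claim}
h(r_*)>M_0\ell\qquad\text{and}\qquad y=\ell\ \text{ on }B_{r_*}.
\end{equation}
Write
\[
y=\ell+y_1-y_2,\qquad y_1:=(y-\ell)_+,\qquad y_2:=(\ell-y)_+ .
\]
By monotonicity, $y_1$ vanishes outside $B_{r_*}$ and $y_2$ vanishes on $\overline B_{r_*}$. Since $y'(r_*)=0$, both $y_1$ and $y_2-\ell$ belong to $H^2(\R^d)$, and
\[
w_1:=Ay_1=(w-\alpha^2\ell)\mathbf 1_{\{r<r_*\}},\qquad w_2:=Ay_2=(\alpha^2\ell-w)\mathbf 1_{\{r>r_*\}} .
\]
Let $O_1:=O\cap(0,r_*)$ and $O_2:=O\cap(r_*,\infty)$. By \eqref{eq:contact}, each $w_i$ is continuous on $(0,\infty)$ and nonnegative outside $O_i$. On an open set where $y_i$ vanishes, \eqref{eq:LM} gives $My_i=J'*y_i\geq0$. The equation $My=h$ on $O$ therefore yields
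\begin{equation}\label{eq:super}
Lw_1\geq h-M_0\ell\ \text{ on }O_1,\qquad Lw_2\geq M_0\ell-h\ \text{ on }O_2 .
\end{equation}

We now observe that, for $i=1,2$,
\begin{equation}\label{eq:mp}
Lw_i\geq0\ \text{ on }O_i\quad\Longrightarrow\quad y_i\equiv0 .
\end{equation}
Suppose that $w_i$ takes a negative value. By \eqref{eq:origin} for $i=1$, or \eqref{eq:infinity} for $i=2$, it attains a negative global minimum, necessarily at a point of $O_i$. At that point \eqref{eq:LM} and \eqref{eq:signs} give
\[
Lw_i\leq\Big(a\alpha^2+\kappa-\int J\Big)\min w_i<0,
\]
a contradiction. Hence $w_i\geq0$. Since $G_1>0$, the function $y_i=G_1*w_i$ is then either everywhere positive or identically zero. It vanishes at $r_*$, so \eqref{eq:mp} follows.

Suppose that $h(r_*)\leq M_0\ell$. Then $h\leq M_0\ell$ on $O_2$, and \eqref{eq:super}--\eqref{eq:mp} give $y_2\equiv0$. This means that $y\geq\ell$ everywhere, so $\ell=0$, contradicting $h(r_*)>0$. Hence $h(r_*)>M_0\ell$. Now $h\geq M_0\ell$ on $O_1$, and the same argument gives $y_1\equiv0$. This proves \eqref{eq:claim}.

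\textit{Step 5: positivity of $\mu$.} We have $y\not\equiv0$, since otherwise \eqref{eq:flux} would give $\int h\leq1$. By Step 3 and \eqref{eq:claim}, the zero set of $p$ is therefore an interval $(0,R]$ with $0<R<\infty$. Outside $\overline B_R$ we have $\mu=0$ by Step 2. In $B_R$, using Step 4 with $r_*=R$,
\[
\mu=h-M_0\ell+J'*y_2\geq h-h(R)\geq0 .
\]
Finally, $w$ is continuous, constant in $B_R$, and $C^1$ up to the boundary outside $B_R$. By \eqref{eq:mu}, $\mu$ is thus a measure with $\mu(B_R)=m(R-)$, and its restriction to $\partial B_R$ is uniform with mass $m(R+)-m(R-)$. By \eqref{eq:flux} this mass is nonnegative, and the total mass is $m(R+)=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:obstacle}]
Apply Lemma \ref{lem:obstacle} to $h_\e:=p_\e*h$, with the same $\e$ in \eqref{eq:L}, to obtain $R_\e$, $y_\e$ and $\mu_\e$. The radii stay bounded as $\e\to0$. Otherwise $h_\e(R_\e)\leq\|h\|_{L^1}/|B_{R_\e}|\to0$ along a sequence, and Fatou's lemma gives
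\[
\int h\leq\liminf\int(h_\e-h_\e(R_\e))_+\leq1 .
\]
So along a sequence we have $R_\e\to R$ and $\mu_\e\to\mu$ narrowly, where $\mu\in\PP$ is radial and supported in $\overline B_R$.

The Fourier transform of $y_\e=M^{-1}(h_\e-\mu_\e)$ converges pointwise to that of $y=G_\sigma*(h-\mu)$. It is dominated by $C(\alpha^2+|\xi|^2)^{-1}$, which is in $L^2$, so $y_\e\to y$ in $L^2$. Hence the continuous function $y$ is radially nonincreasing and constant on $\overline B_R$.

Given $r<R$, choose continuity points $r_1,r_2$ of $h$ with $r<r_1<r_2<R$. For small $\e$ in our sequence, $\mu_\e\geq(h_\e(r_1)-h_\e(r_2))\dd x$ on $B_r$. The constant tends to $h(r_1)-h(r_2)>0$, which gives the last statement.
\end{proof}

\subsection{Symmetrisation}

For $\rho\in\PP$, the function $\phi:=G_1*\rho$ is nonnegative, has integral $\alpha^{-2}$, and lies in $H^{2-\sigma}\subset L^2$. We define the radial distribution
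\[
\rho^\sharp:=A\phi^* .
\]
The second part of the next lemma is the inequality of Talenti's type announced in the introduction.

\begin{lem}\label{lem:sym}
For every $\rho\in\PP$ we have $\rho^\sharp\in H^{-\sigma}$, and:
\begin{enumerate}
\item $Q(\rho^\sharp)\leq Q(\rho)$, with equality only if $\rho$ is a translate of $\rho^\sharp$;
\item $\langle\rho^\sharp,y\rangle\leq y(0)$ for every radial nonincreasing $y\in H^\sigma(\R^d)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s:=2-\sigma\in[0,1)$. By \eqref{eq:hyp},
\[
Q(\rho)=\langle\phi,A^s\phi\rangle-\langle\phi,G_{\sigma-1}*H*\phi\rangle .
\]
If $s=0$, the first term is unchanged by rearrangement. If $s>0$, it equals
\[
\frac s{\Gamma(1-s)}\int_0^\infty\big(\|\phi\|_{L^2}^2-e^{-\alpha^2t}\langle\phi,p_t*\phi\rangle\big)\frac{\dd t}{t^{1+s}},
\]
which by \eqref{eq:riesz} does not increase. In particular $\rho^\sharp\in H^{-\sigma}$. The kernel $G_{\sigma-1}*H$ is integrable and strictly decreasing, being a mixture of Gaussians $p_t$ with $t>0$. So \eqref{eq:riesz} and its equality case give (1).

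For (2), fix $r,t>0$ and choose a set $S$ with $|S|=|B_r|$ and $\int_S\phi=\int_{B_r}\phi^*$. By \eqref{eq:riesz} with $f=\mathbf 1_S$,
\[
\int_{B_r}(\phi^*-e^{-tA}\phi^*)\leq\int_S(\phi-e^{-tA}\phi)=\int_0^t\int_Se^{-\tau A}\rho\dd x\dd\tau\leq t .
\]
The function $y$ is continuous and nonnegative, and its superlevel sets are centred balls. Integrating over the levels in $(0,y(0))$ we get
\[
\big\langle t^{-1}(1-e^{-tA})\phi^*,y\big\rangle\leq y(0).
\]
Since $\phi^*\in H^{2-\sigma}$ and $y\in H^\sigma$, we may let $t\to0$ by dominated convergence in Fourier variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
Let $\rho$ be a minimiser, and set $h:=K\rho^\sharp=H*\phi^*$. This function is in $L^1\cap L^2$ and has integral $\widehat H(0)/\alpha^2>1$. It is radial and strictly decreasing, since $p_t*\phi^*$ is so for every $t>0$ and $H$ is not a multiple of $\delta_0$. Let $R$, $\mu$ and $y$ be given by Proposition \ref{prop:obstacle}, and let $\nu:=\rho^\sharp-\mu$. Expanding the quadratic forms gives
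\[
Q(\rho^\sharp)-Q(\mu)=2(\mu-h,\nu)+\|\nu\|^2+(\nu,K\nu).
\]
The function $y=A^{-\sigma}(h-\mu)\in H^\sigma$ equals $y(0)$ on $\supp\mu$. Hence, by Lemma \ref{lem:sym}(2),
\[
(\mu-h,\nu)=\langle\mu-\rho^\sharp,y\rangle=y(0)-\langle\rho^\sharp,y\rangle\geq0 .
\]
Since $(\nu,K\nu)\geq0$ and $\mu\in\PP$, we conclude that
\[
2e_*=Q(\rho)\geq Q(\rho^\sharp)\geq Q(\mu)+\|\nu\|^2\geq2e_*+\|\nu\|^2 .
\]
So equality holds throughout. By Lemma \ref{lem:sym}(1), after a translation we have $\rho=\rho^\sharp=\mu$.

It follows that $W*\rho=-y$. This function is radially nondecreasing and constant on $\overline B_R$, and integrating it against $\rho$ identifies the constant as $2e_*$. If $R=0$, then $W=W*\rho$ would be nondecreasing, contrary to Lemma \ref{lem:basic}(2). So $R>0$, and Proposition \ref{prop:obstacle} gives statement (1). Finally, $W*\rho$ is analytic outside $\overline B_R$ and tends to $0\neq2e_*$ at infinity. It cannot equal $2e_*$ on an annulus outside $\overline B_R$, and by monotonicity it is strictly larger there.
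\end{proof}

\begin{rem}\label{rem:explicit}
Consider the Morse potential with $d=3$, in the notation of the proof of Lemma \ref{lem:morse}. Applying $(\alpha^2-\Delta)^2(\beta^2-\Delta)^2$ to $W*\rho=2e_*$ shows that $(\Delta+k_0^2)(\Delta-k_1^2)\rho$ is constant in $B_R$, where
\[
k_0^2=\frac{\sqrt\lambda\,\alpha^2-\beta^2}{1-\sqrt\lambda},\qquad k_1^2=\frac{\sqrt\lambda\,\alpha^2+\beta^2}{1+\sqrt\lambda}.
\]
Hence, for some constants $c_0,c_1,c_2$ and $c_3\geq0$,
\[
\rho=\Big(c_0+c_1\frac{\sin k_0r}r+c_2\frac{\sinh k_1r}r\Big)\mathbf 1_{B_R}\dd x+c_3\,\mathcal H^2|_{\partial B_R}.
\]
\end{rem}

\section{Uniqueness and stability}\label{sec:unique}

\subsection{Convexity near the support}

Let $\rho$ and $R$ be as in Theorem \ref{thm:shape}. For every $\mu\in\PP$ we have the exact expansion
\begin{equation}\label{eq:expand}
E(\mu)-e_*=\int(W*\rho-2e_*)\dd\mu+\frac12Q(\mu-\rho).
\end{equation}
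The integral is nonnegative, and it vanishes if $\supp\mu\subset\overline B_R$. To deal with the second term, we call a compactly supported distribution $\nu$ \emph{balanced} if its mass and first moments vanish, that is, if $\widehat\nu(0)=0$ and $\nabla\widehat\nu(0)=0$.

\begin{thm}\label{thm:convex}
There exist $R'>R$ and $c>0$ such that $Q(\nu)\geq c\|\nu\|^2$ for every balanced $\nu\in H^{-\sigma}$ supported in $\overline B_{R'}$.
\end{thm}

The proof rests on two lemmas. In the first we allow complex-valued $\nu$, with $Q$ defined by its Fourier expression.

\begin{lem}\label{lem:psd}
If $\nu\in H^{-\sigma}$ is supported in $\overline B_R$ and $\widehat\nu(0)=0$, then $Q(\nu)\geq0$.
\end{lem}

\begin{proof}
Since $Q(\nu)=Q(\operatorname{Re}\nu)+Q(\operatorname{Im}\nu)$, we may take $\nu$ real. By dilating and mollifying, we may also assume that $\nu\in C_c^\infty(B_R)$. Then $\rho+t\nu\in\PP$ for small $t$ by Theorem \ref{thm:shape}(1), and \eqref{eq:expand} gives $t^2Q(\nu)\geq0$.
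\end{proof}

The second lemma uses the fact that the support is a ball. Its proof passes between functions of exponential type in one and in several variables, a device familiar from the theory of radial positive definite functions \cite{Rudin}.

\begin{lem}\label{lem:divide}
If $\nu\in H^{-\sigma}$ is balanced and supported in $\overline B_R$, then
\[
\int\widehat W(\xi)\,|\widehat\nu(\xi)|^2\,|\xi|^{-2}\dd\xi\geq0 .
\]
\end{lem}

\begin{proof}
By the Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{Hormander}, the Fourier transforms of distributions supported in $\overline B_R$ are exactly the entire functions bounded by $C(1+|\zeta|)^ne^{R|\operatorname{Im}\zeta|}$ for some $C$ and $n$.

For a unit vector $\omega$ let $F(k):=\widehat\nu(k\omega)/k$. As $\nu$ is balanced, $F$ is entire, satisfies a bound of this kind in one variable, and has $F(0)=0$. For almost every $\omega$ we also have
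\begin{equation}\label{eq:slice}
\int_\R|F(k)|^2(\alpha^2+k^2)^{-\sigma}|k|^{d-1}\dd k<\infty .
\end{equation}
Fix such an $\omega$ and write $F(k)=F_0(k^2)+kF_1(k^2)$ with $F_0,F_1$ entire. Consider the $d+1$ entire functions on $\mathbb C^d$
\[
F_0(\zeta\cdot\zeta),\qquad \zeta_1F_1(\zeta\cdot\zeta),\quad\dots,\quad\zeta_dF_1(\zeta\cdot\zeta),
\]
where $\zeta\cdot\zeta=\sum_j\zeta_j^2$. They all vanish at the origin. If $k^2=\zeta\cdot\zeta$, then $|k|\leq|\zeta|$ and
\[
2(\operatorname{Im}k)^2=|k^2|-\operatorname{Re}k^2\leq2|\operatorname{Im}\zeta|^2 .
\]
So these functions are the Fourier transforms of distributions supported in $\overline B_R$, which belong to $H^{-\sigma}$ by \eqref{eq:slice}. Applying Lemma \ref{lem:psd} to each of them and adding, we get
\[
0\leq\int_0^\infty\widehat W(k)\big(|F_0(k^2)|^2+k^2|F_1(k^2)|^2\big)k^{d-1}\dd k
=\frac12\int_\R\widehat W(|k|)\,|\widehat\nu(k\omega)|^2\,|k|^{d-3}\dd k .
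\]
It remains to integrate over $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Let $\nu\neq0$ be balanced and supported in $\overline B_R$. Lemmas \ref{lem:divide} and \ref{lem:basic}(3) give
\begin{equation}\label{eq:strict}
Q(\nu)\geq(2\pi)^{-d}\int\widehat W(\xi)\Big(1-\frac{k_0^2}{|\xi|^2}\Big)|\widehat\nu(\xi)|^2\dd\xi>0,
\end{equation}
since the weight multiplying $|\widehat\nu|^2$ is positive almost everywhere.

If the theorem fails, there are balanced $\nu_n$, supported in $\overline B_{R+1/n}$, with $\|\nu_n\|=1$ and $Q(\nu_n)\leq1/n$. A subsequence converges weakly in $H^{-\sigma}$ to a balanced $\nu$ supported in $\overline B_R$. The supports are uniformly bounded, so $\widehat\nu_n\to\widehat\nu$ locally uniformly. The multiplier of $K$ vanishes at infinity, and therefore
\[
(\nu,K\nu)=\lim_n(\nu_n,K\nu_n)\geq1\geq\|\nu\|^2 .
\]
Thus $\nu\neq0$ and $Q(\nu)\leq0$, contradicting \eqref{eq:strict}.
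\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\eqref{it:unique}]
A minimiser exists by Lemma \ref{lem:compact}. Given two minimisers, Theorem \ref{thm:shape} lets us translate them to radial measures $\rho$ and $\mu$ supported on balls, labelled so that $\supp\mu\subset\supp\rho$. Then $\mu-\rho$ is balanced, and \eqref{eq:expand} gives $Q(\mu-\rho)=0$. By Theorem \ref{thm:convex}, $\mu=\rho$.
\end{proof}

From now on $\rho_*$ denotes the radial minimiser and $\overline B_R$ its support.

\subsection{Quadratic growth of the energy}

To pass from Theorem \ref{thm:convex} to arbitrary measures, we show that mass lying away from $\overline B_R$ has a cost proportional to its size.

\begin{proof}[Proof of Theorem \ref{thm:main}\eqref{it:stable}]
Suppose that the inequality fails. Then there are $\mu_n\in\PP$ with
\begin{equation}\label{eq:contra}
\delta_n:=E(\mu_n)-e_*<\frac1n\inf_z\|\mu_n-\rho_*(\cdot-z)\|^2 .
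\end{equation}
The norms on the right are bounded, so $\delta_n\to0$. By Lemma \ref{lem:compact} and uniqueness we may assume that $\mu_n\to\rho_*$ narrowly. Fix $R_1\in(R,R')$ and write
\[
\mu_n=(1-t_n)\mu_n'+t_n\mu_n'',
\]
where $\mu_n',\mu_n''\in\PP$ are concentrated on $B_{R_1}$ and on its complement, respectively. Then $t_n\to0$ and $\mu_n'\to\rho_*$ narrowly. By \eqref{eq:sup} and Theorem \ref{thm:shape}(2), there is $\gamma>0$ such that $W*\mu_n'\geq2e_*+\gamma$ outside $B_{R_1}$ for large $n$. All three terms in the identity
\[
\delta_n=(1-t_n)^2\big(E(\mu_n')-e_*\big)+t_n(1-t_n)\int(W*\mu_n'-2e_*)\dd\mu_n''+t_n^2\big(E(\mu_n'')-e_*\big)
\]
are then nonnegative. It follows that $t_n\leq C\delta_n$ and $E(\mu_n')-e_*\leq C\delta_n$.

The centre of mass $z_n$ of $\mu_n'$ tends to zero. So, for large $n$, the measure $\mu_n'(\cdot+z_n)-\rho_*$ is balanced and supported in $\overline B_{R'}$. By \eqref{eq:expand} and Theorem \ref{thm:convex}, its squared norm is at most $C\delta_n$. Since $\|\mu_n-\mu_n'\|\leq Ct_n$, we obtain $\|\mu_n-\rho_*(\cdot-z_n)\|^2\leq C\delta_n$. This contradicts \eqref{eq:contra} for large $n$.
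\end{proof}

\section{Many-particle limit}\label{sec:limit}

For every configuration we have $E(\mu_{\bX})=E_N(\bX)+W(0)/(2N)$. Discrete minimisers are therefore the minimisers of $E$ among empirical measures of $N$ points. We bound their excess energy, and then convert this bound into a distance.

\subsection{Approximation of the energy}

We use stratified sampling, which in the study of energies goes back at least to \cite{Alexander}.

\begin{lem}\label{lem:upper}
For every $N\geq2$ there is $\bY\in\R^{Nd}$ with $E(\mu_{\bY})-e_*\leq CN^{-1-b/d}$.
\end{lem}

\begin{proof}
There is a curve $\gamma\colon[0,1]\to\R^d$, H\"older continuous of exponent $1/d$, whose image contains $\overline B_R$; one may take a rescaled Peano curve \cite{Milne}. Push $\rho_*$ forward to $[0,1]$ by the Borel map $x\mapsto\min\gamma^{-1}(x)$. Cut the resulting measure into $N$ consecutive pieces of mass $1/N$, splitting atoms if necessary, and map them back by $\gamma$. This gives $\rho_*=\frac1N\sum_i\rho_i$ with $\rho_i\in\PP$ and
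\[
\sum_{i=1}^N(\diam\supp\rho_i)^d\leq C .
\]
Let $\bY=(Y_1,\dots,Y_N)$ have independent entries with laws $\rho_i$. They lie in $\overline B_R$, so \eqref{eq:expand} gives $E(\mu_{\bY})-e_*=\frac12Q(\mu_{\bY}-\rho_*)$. The random measures $\delta_{Y_i}-\rho_i$ are independent and have mean zero. Hence, by Lemma \ref{lem:basic}(2) and H\"older's inequality,
\begin{align*}
\mathbb E\,Q(\mu_{\bY}-\rho_*)&=\frac1{N^2}\sum_{i=1}^N\iint\big(W(0)-W(x-x')\big)\dd\rho_i(x)\dd\rho_i(x')\\
&\leq\frac C{N^2}\sum_{i=1}^N(\diam\supp\rho_i)^b\leq CN^{-1-b/d}.
\end{align*}
Some realisation of $\bY$ satisfies the same bound.
\end{proof}

\subsection{Convergence of discrete minimisers}

\begin{lem}\label{lem:distance}
If $\mu\in\PP$ is supported in $\overline B_{R+1}$, then $d_1(\mu,\rho_*)\leq C\|\mu-\rho_*\|^{1/\sigma}$. For every $\bX\in\R^{Nd}$ we have $d_1(\mu_{\bX},\rho_*)\geq cN^{-1/d}$.
\end{lem}

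\begin{proof}
Recall that $d_1(\mu,\rho_*)$ is the supremum of $\int f\dd(\rho_*-\mu)$ over $1$-Lipschitz functions $f$. After subtracting a constant and cutting off outside $\overline B_{R+1}$, we may take $f$ to be $C$-Lipschitz and supported in $B_{R+2}$. Let $f_\e$ be its mollification at scale $\e\leq1$. Then $\|f-f_\e\|_{L^\infty}\leq C\e$ and $\|f_\e\|_{H^\sigma}\leq C\e^{1-\sigma}$, so that
\[
d_1(\mu,\rho_*)\leq C\e+C\e^{1-\sigma}\|\mu-\rho_*\| .
\]
The norm $\|\mu-\rho_*\|$ is bounded independently of $\mu$, so we may take $\e$ to be a small multiple of $\|\mu-\rho_*\|^{1/\sigma}$. This proves the first statement.

For the second, let $f$ be the distance to the set of particles. If $c'$ is small, the $N$ balls of radius $c'N^{-1/d}$ around the particles cover at most half of $B_{R/2}$. By Theorem \ref{thm:shape}(1) we get $\int f\dd\rho_*\geq cN^{-1/d}$, whereas $\int f\dd\mu_{\bX}=0$.
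\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\eqref{it:rate}]
Let $\bX_N=(x_1,\dots,x_N)$ be a discrete minimiser, and write $\mu_N:=\mu_{\bX_N}$ and $\delta_N:=E(\mu_N)-e_*$. Then $\delta_N$ is the quantity in \eqref{eq:gap}. It is positive by part \eqref{it:unique}, and Lemma \ref{lem:upper} gives
\[
\delta_N\leq CN^{-1-b/d}=CN^{-2\sigma/d}.
\]
By part \eqref{it:stable} we can translate $\bX_N$ so that $\|\mu_N-\rho_*\|^2\leq C\delta_N$. We work with this translate for the moment.

Moving $x_i$ to the origin cannot lower the energy, and so
\[
W*\mu_N(x_i)\leq W*\mu_N(0)+\frac2N\|W\|_{L^\infty}.
\]
With \eqref{eq:sup} this gives $W*\rho_*(x_i)\leq2e_*+o(1)$, uniformly in $i$ and in the choice of the minimiser. By Theorem \ref{thm:shape}(2),
\begin{equation}\label{eq:confine}
\max_i|x_i|\leq R+o(1).
\end{equation}
For large $N$ we can therefore use both parts of Lemma \ref{lem:distance}, and we find
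\[
cN^{-1/d}\leq d_1(\mu_N,\rho_*)\leq C\delta_N^{1/(2\sigma)}\leq CN^{-1/d}.
\]
This chain proves \eqref{eq:gap}, and it proves \eqref{eq:rate} for our translate. The centre of mass of $\mu_N$ has norm at most $d_1(\mu_N,\rho_*)$. Recentring thus at most doubles the distance, while the lower bound holds for every configuration. So \eqref{eq:rate} and \eqref{eq:confine} also hold for the centred minimiser.

Finally, since $\mu_N\to\rho_*$ and $\supp\rho_*=\overline B_R$, the distance from a point of $\overline B_R$ to the nearest particle tends to zero, uniformly on $\overline B_R$. Together with \eqref{eq:confine}, this is convergence in the Hausdorff distance.
\end{proof}

\end{document}
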